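\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hc}{\hat{c}_2}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Collapsing and the cone conjecture]{Collapsing Ricci-flat metrics and the cone conjecture for Calabi-Yau threefolds}
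\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Morrison-Kawamata cone conjecture for the nef cone of every smooth Calabi-Yau threefold. Unless the threefold is birational to a finite quotient of a torus or of the product of a $K3$ surface and an elliptic curve, we show that every real class on the boundary of its K\"ahler cone is pulled back from a K\"ahler class by a contraction. Ricci-flat metrics that collapse along a segment in the K\"ahler cone must then collapse along a holomorphic fibration.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $(X,\omega_X)$ be a compact K\"ahler manifold with $c_1(X)=0$, and let $\alpha$ lie on the boundary of its K\"ahler cone. Yau's theorem provides Ricci-flat K\"ahler metrics
\begin{equation}\label{ray}
\omega(t)\in\alpha+e^{-t}[\omega_X],\qquad t\ge0,
\end{equation}
whose volume tends to zero if $\alpha^{\dim X}=0$. Suppose that $\alpha$ is \emph{semiample}, that is, the pullback of a K\"ahler class by a surjective holomorphic map $\pi:X\to B$ with connected fibers and normal base. Building on \cite{To2}, Tosatti-Weinkove-Yang \cite{TWY} proved that away from the singular fibers $\omega(t)$ converges locally uniformly to a canonical metric on $B$, while the rescaled fibers become Ricci-flat. Hein-Tosatti \cite{HT} showed that the convergence is smooth. The Gromov-Hausdorff limits have since been identified, both for Ricci-flat metrics \cite{Sz} and for the K\"ahler-Ricci flow \cite{LTZ}.

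All of this takes the fibration as given. Does every collapse arise from one? This question underlies the problems on general nef classes in Tosatti's survey \cite{To3}. For rational $\alpha$ it is the semiampleness conjecture, which was recently proved in \cite{OAI}. But the boundary of the K\"ahler cone is not known to contain any nonzero rational class. On tori and $K3$ surfaces there are irrational boundary classes with no fibration and quite different metric behavior \cite{To3,FO}.

For projective manifolds, Morrison's cone conjecture \cite{Mo}, in the form given by Kawamata \cite{Ka}, predicts that such divisor classes can only be created by an infinite automorphism group. The conjecture is known for surfaces \cite{Tot} and abelian varieties \cite{PS}, and largely for hyperk\"ahler manifolds, where a Torelli theorem is available. Morrison's original case of Calabi-Yau threefolds has remained open; see the survey \cite{LOP}. Wilson and Kawamata showed that the nef cone is locally rational polyhedral at big classes \cite{Wi1,Ka}, and Wilson found fibrations under further numerical hypotheses \cite{Wi2}. There are also results for Picard number two \cite{LP}, for quotients of tori \cite{OS}, and over a base of positive dimension \cite{Ka,Li}. The difficulty is to control the irrational nef classes of volume zero, which are exactly the irrational limits of collapsing metrics.

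\subsection{The K\"ahler cone of a Calabi-Yau threefold}
In this paper a \emph{Calabi-Yau threefold} is a compact K\"ahler threefold $X$ with $K_X\cong\OO_X$ and $H^1(X,\OO_X)=0$. It is projective, and $H^{1,1}(X,\R)$ is the space $N^1(X)$ of real divisor classes. Let $\mathrm{Nef}^e(X)$ be the cone of classes that are nef and effective. It contains the K\"ahler cone. Our main result is the cone conjecture for $\mathrm{Nef}^e(X)$.

\begin{theorem}\label{main1}
Let $X$ be a Calabi-Yau threefold. There is a rational polyhedral cone $\Pi$, spanned by semiample divisors, such that
$$\mathrm{Nef}^e(X)=\bigcup_{\gamma\in\Aut(X)}\gamma^*\Pi,$$
and the interiors of $\Pi$ and $\gamma^*\Pi$ are disjoint unless $\gamma^*=\mathrm{id}$.
\end{theorem}

We also describe the closed cone. The integral $\int_X|\mathrm{Rm}|^2\omega(t)^3$ is a fixed positive multiple of $c_2(X)\cdot[\omega(t)]$. So part (i) below concerns the degenerations along which the $L^2$ norm of the curvature tends to zero.

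\begin{theorem}\label{main2}
Let $X$ be a Calabi-Yau threefold.
\begin{enumerate}
\item[(i)] There is a contraction $\varphi:X\to B_0$ such that the nef classes orthogonal to $c_2(X)$ are exactly the pullbacks of the nef classes on $B_0$.
\item[(ii)] Suppose that $X$ is not birational to a finite quotient of an abelian threefold, nor to a finite quotient of the product of a $K3$ surface and an elliptic curve. Then every nef class in $H^{1,1}(X,\R)$ is semiample. The same conclusion holds whenever $\Aut(X)$ is finite.
\end{enumerate}
\end{theorem}

Some exceptions in (ii) are unavoidable. Let $X=(S\times E)/(\iota,-1)$, where $\iota$ is the covering involution of a general Enriques surface $S/\iota$ and $E$ is an elliptic curve. The nef cone of $S/\iota$ is round, and its irrational boundary rays pull back to nef classes that are not semiample.

Both theorems use the preprint \cite{OAI} for rational nef classes. We do not address the cone conjecture for the movable cone.

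\subsection{Collapsing of Ricci-flat metrics}
Theorem \ref{main2} removes the fibration hypothesis from the results above. Together with \cite{To1} when $\alpha^3>0$, and with \cite{To2,TWY,HT} when $\alpha^3=0$, it gives the following answer to the convergence questions of \cite[Section 3]{To3}.

\begin{corollary}
Let $X$ be as in Theorem \ref{main2}.(ii), and let $\alpha$ be any nonzero nef class. Then there is a contraction $\pi:X\to B$ such that the metrics \eqref{ray} converge, weakly on $X$ and locally smoothly outside a proper subvariety, to the pullback of a singular K\"ahler metric on $B$. The limit does not depend on $\omega_X$.
\end{corollary}

\subsection{Remarks on the proofs}
The proofs are algebraic. Let $D$ be a nef class with $D^3=0$.

If $c_2\cdot D>0$, we follow Wilson \cite{Wi2} and approximate multiples of $D$ by line bundles. By Riemann-Roch these have more sections than their volume predicts. A monomial count in the spirit of Okounkov bodies \cite{LM} turns the excess into a bound for Seshadri constants. The differentiation technique of Ein-K\"uchle-Lazarsfeld \cite{EKL} then produces a fibration.

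The main work is the case $c_2\cdot D=0$, where there is no excess. The curvature identity above suggests that the tangent bundle is almost flat. We prove a version of this: on a suitable singular model, very high symmetric powers of $T$ or $\Omega$ have many sections after twisting by a class of volume about one (Proposition \ref{sections}). We then show that almost flatness and holonomy $SU(3)$ force the existence of an \emph{integral} pseudoeffective class of universally bounded degree (Theorem \ref{flat}). This is the source of rationality.

Theorem \ref{flat} combines a Wronskian with the successive minima of Ambro-Ito \cite{AI} and with the foliations attached to small Seshadri constants, as in Hwang-Keum \cite{HK}. We recall the device of estimating a jet determinant along the diagonal, on a $\PP^1$-bundle over the square of a variety, from the recent work on abundance, and claim no priority for it. The contraction $\varphi$ is the maximal $c_2$-contraction of Oguiso-Sakurai \cite{OS}. What is new in Theorem \ref{main2}.(i) is that it accounts for all real classes.

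Section \ref{prelim} collects preliminaries, and Section \ref{positive} treats the case $c_2\cdot D>0$. Theorem \ref{flat} is proved in Section \ref{almostflat} and Theorem \ref{main2}.(i) in Section \ref{null}. Section \ref{cone} completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{Conventions and known results}
A \emph{model} is a normal projective $\Q$-factorial threefold $Y$ with canonical singularities and $K_Y\sim0$ that is birational to a Calabi-Yau threefold. Its class group is finitely generated. Flops preserve smoothness \cite{Ko}, so $Y$ has a crepant resolution which is a Calabi-Yau threefold. A \emph{class} is an element of the real vector space $N^1(Y)$. A \emph{contraction} is a surjective morphism with connected fibers onto a normal projective variety. A divisor is \emph{mobile} if it moves in a linear system of positive dimension without fixed components.

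The letter $H$ denotes a very ample divisor, $D$ a nonzero nef class, and $D_t=D+tH$. A curve $C$ is \emph{null} if $D\cdot C=0$. We write $\nu$ for the numerical dimension of $D$, so that $D_t^3$ is comparable to $t^{3-\nu}$. The \emph{rational span} of $D$ is the smallest rational subspace containing it. The letters $c,C$ also denote positive constants.

By the Hodge index theorem, the form $H\cdot x\cdot y$ is nondegenerate with one positive eigenvalue, and $D\cdot x\cdot y$ has exactly one positive eigenvalue. In particular, when $\nu=2$,
\begin{equation}\label{hodge}
D^2\cdot x=0\ \Longrightarrow\ D\cdot x^2\le0,\quad\text{with equality only if }D\cdot x\in\R D^2.
\end{equation}
We use the following results.

\smallskip
(K1) On a model, nef effective classes are semiample \cite{KMM,Ka}, also relative to a contraction. Rational nef classes are semiample. The latter is the case $\Delta=0$ of the theorem of \cite{OAI}: if $(Y,\Delta)$ is a projective klt $\Q$-pair, $K_Y+\Delta$ is pseudoeffective, $M$ is a nef $\Q$-Cartier divisor and $K_Y+\Delta+M$ is nef, then $K_Y+\Delta+M$ is numerically semiample.

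\smallskip
(K2) Let $Y$ be a projective canonical threefold with $K_Y\sim0$. Outside a finite set it is locally the product of a disc and a surface with at worst Du Val singularities. Its orbifold Chern class $\hc$ is the rational linear form with $\hc\cdot S=e_{\rm orb}(S)-S^3$ for general very ample $S$. It is nonnegative on nef classes. If it vanishes on an ample class, then $Y=A/G$ for an abelian threefold $A$ and a finite group $G$ acting freely in codimension one \cite{SBW}.

A crepant partial resolution raises the orbifold Euler number of a surface. Indeed, contracting a curve through Du Val points of orders $g_i$ to a point of order $g$ lowers it by $2-\sum(1-1/g_i)-1/g$, which is positive for each Dynkin diagram. Hence $\hc(Y')\cdot\pi^*N\ge\hc(Y)\cdot N$ for $\pi:Y'\to Y$ crepant and $N$ nef. If $Y'$ is smooth, the difference is $\sum e_Z\,N\cdot Z$, where $Z$ runs over the curves in $Y_{\rm sing}$ and $e_Z>0$.

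\smallskip
(K3) Let $U$ be the smooth locus of a model $Y$, and $\Fr\to U$ the $SL_3$-bundle of unimodular tangent frames. A \emph{tensor sheaf} is the reflexive extension to $Y$ of a bundle associated with $\Fr$. If $\G$ is a tensor sheaf and $H^0(U,\G(M))\ne0$, then $M$ is pseudoeffective \cite{CP}. Thus $T_Y$ is semistable for every polarization. By \cite{Fl}, $T_Y$ is semistable on a general complete intersection curve of high degree, and then so are all tensor sheaves.

\smallskip
(K4) By the decomposition theorem and the Bochner principle \cite{HP,GGK}, a model with $\hc\ne0$ is of one of two kinds. Either it has a finite cover $S\times E$, \'etale in codimension one, with $S$ a possibly singular $K3$ surface and $E$ an elliptic curve; then $\hc$ is a positive multiple of the class of $E$. Or no tensor sheaf associated with a nontrivial irreducible representation has a nonzero section, that is, $H^0(\Fr,\OO)=\C$. In the second case we say that $Y$ has \emph{full holonomy}.

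\smallskip
(K5) For a contraction of a normal projective variety onto a $\Q$-factorial one, a nef class that vanishes on all contracted curves is a pullback \cite[Theorem 1.2]{Le}. If a Calabi-Yau threefold contracts onto a surface, that surface is klt \cite{Am}, hence $\Q$-factorial.

\smallskip
(K6) A pseudoeffective class is the sum of an effective class and a \emph{movable} class, meaning a limit of positive multiples of mobile divisors \cite{Na}.

\subsection{Four lemmas}
A \emph{null step} is the flop or divisorial contraction of an extremal ray in $D^\perp$. It leads to another model, and all classes in the rational span of $D$ descend. It preserves their nefness, and the property of being covered by null curves. By (K2) it preserves the condition $\hc\cdot D=0$. A null flop also preserves the number $\hc\cdot D$ and the form $D\cdot x\cdot y$.

\begin{lemma}\label{mmp}
Let $E$ be an effective $\R$-divisor on a model $Y$. After finitely many null steps, each negative for $E$, the transform of $E$ is nonnegative on $\NE\cap D^\perp$. If $Y$ is smooth, $E$ is mobile and $D+E$ is not big, then all steps are flops, and at the end $E$ is semiample and $D^2E=DE^2=E^3=0$.
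\end{lemma}
\begin{proof}
Run the minimal model program for $K_Y+\ve E$ on the face $\NE\cap D^\perp$. It terminates \cite{Sh}. A mobile $E$ is negative on only finitely many curves, all in its base locus. So only flops occur, and at the end $D+\ve E$ is nef for small $\ve$. If it is not big, then $(D+\ve E)^3$ vanishes identically. The class $E^2$ is represented by an effective cycle containing all base curves, so these are null. Hence $E$ is nef, and (K1) applies.
\end{proof}

Suppose that null curves cover $Y$. Choose a surface in the Chow variety parametrizing a covering family of them, resolve it, and normalize the family. We get a contraction $p:\mathcal C\to B$ with one-dimensional fibers onto a smooth surface, and a generically finite map $e:\mathcal C\to Y$. By (K5),
\begin{equation}\label{family}
e^*D=p^*D_B\quad\text{with $D_B$ nef.}
\end{equation}

\begin{lemma}\label{covered}
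If $\nu=2$ and null curves cover $Y$, then $D$ is semiample.
\end{lemma}
\begin{proof}
Here $D_B^2>0$, so $D_B$ is effective. Therefore $D$ is effective.
\end{proof}

The next lemma is a form of the differentiation argument of \cite{EKL}.

\begin{lemma}\label{diff}
Let $L$ be a line bundle on a smooth projective variety $Z$, and $z$ a general point. Let $W\ni z$ be an irreducible subvariety and $a\ge0$. If every section of $L$ with multiplicity greater than $a$ at $z$ vanishes on $W$, then $\mult_Ws\ge\mult_zs-a$ for all $s\in H^0(L)$.
\end{lemma}
\begin{proof}
We may take $a$ to be an integer. Over an open set $U\subset Z$, the spaces $V_j(x)=H^0(L\otimes\mathfrak m_x^j)$ form vector bundles. Let $\mathcal B_j\subset U\times Z$ be their relative base loci. Shrink $U$ so that every component of any $\mathcal B_j$ which meets the diagonal contains it. For $z\in U$, the set $\{z\}\times W$ then lies in a component $\mathcal W$ of $\mathcal B_{a+1}$ that dominates the second factor.

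Extend $s\in V_j(z)$ to a local section $\sigma(x,y)$ of $V_j$. Its $x$-derivatives of order less than $j-a$ lie in $V_{a+1}$, so they vanish on $\mathcal W$. At a general point of $\mathcal W$ the $x$-directions span the normal space. Hence $\mult_{\mathcal W}\sigma\ge j-a$. Now restrict to $x=z$.
\end{proof}

\begin{lemma}\label{lps}
Let $A,N$ be rational classes on a model, with $A$ ample and $NA^2>0$. For every subsheaf $\G$ of a tensor sheaf, and $kN$ Cartier,
$$h^0(\G(kN))\le\rk\G\left(\frac{k^3}{6}\frac{(NA^2)^3}{(A^3)^2}+Ck^2\right),$$
with $C$ independent of $\G$ and $k$.
\end{lemma}
\begin{proof}
Assume $\G$ saturated. Let $\Gamma$ be the intersection of two general members of $|mA|$, with $m$ as in (K3). Then $\mu_{\max}(\G|_\Gamma)\le0$. After a twist of degree $d$, this bundle has at most $\rk\G\cdot\max(d+1,0)$ independent sections. The conormal bundle of $\Gamma$ is $\OO(-mA)^{\oplus2}$. Filtering by the order of vanishing along $\Gamma$ gives the bound $\rk\G\sum_{i\ge0}(i+1)\max\big(m^2(kN-imA)A^2+1,0\big)$.
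\end{proof}

\section{Classes with positive second Chern class}\label{positive}

In this section $X$ is a Calabi-Yau threefold and $D$ is nef, with $D^3=0$ and $\kappa:=c_2\cdot D>0$. We prove the following.

\begin{proposition}\label{pos}
If $D$ is not semiample, then after finitely many null flops there is a contraction to $\PP^1$, with general fiber $F$, such that $D|_F$ is nonzero, has square zero, and spans an irrational ray. Each of the flops is negative for $F$.
\end{proposition}

\subsection{Two counting lemmas}
We write $\epsilon(P;x)$ for the Seshadri constant of $P$ at $x$.

\begin{lemma}\label{count}
Let $L$ be a line bundle and $P$ an ample class with $\epsilon(P;x)>3$ for some $x$. Then $6h^0(L)\le\vol(L+P)$.
\end{lemma}
\begin{proof}
By continuity we may assume $P$ rational. In coordinates at $x$, attach to each section the exponent of its lowest monomial in the graded lexicographic order. Choose a basis $s_i$ of $H^0(L)$ with distinct exponents $a_i$. For $m$ large and divisible, $mP$ separates $3m$-jets at $x$ \cite[5.1.17]{La}. So it has a section $u_b$ of exponent $b$ for each $b\in\{0,\dots,m-1\}^3$. The sections $s_i^mu_b$ have distinct exponents $ma_i+b$. Thus $h^0(m(L+P))\ge m^3h^0(L)$.
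\end{proof}

\begin{lemma}\label{twocurves}
Let $A$ be ample and $a>0$. Let $C$ be an irreducible curve through a very general point $x$, with $A\cdot C\le a\mult_xC$. Suppose that each very general $y\in C$ lies on an irreducible curve $C_y\ne C$ with $A\cdot C_y\le a\mult_yC_y$. Then there is a mobile divisor $S$, depending only on these curves, such that
$$A-\Big(\frac{A^3}{12a^2}-2a\Big)S\quad\text{is pseudoeffective.}$$
\end{lemma}
\begin{proof}
Some component of the closure of $\bigcup C_y$ contains $C$ and has dimension at least two. Choose in it a prime divisor $S\ni x$. There are only countably many prime divisors that do not move, so $S$ is mobile.

Approximating from below, we may assume $A$ rational. Two applications of Lemma \ref{diff} give $\mult_Ss\ge\mult_xs-2am$ for $s\in H^0(mA)$. So a leading form at $x$ of degree $j$ is divisible by a fixed form of degree at least $j-2am$. These leading forms therefore span a space of dimension at most $2a^2m^2+O(m)$. Since $h^0(mA)\sim m^3A^3/6$, some section has multiplicity at least $mA^3/(12a^2)-o(m)$ at $x$.
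\end{proof}

\subsection{An estimate for Seshadri constants}
Fix a norm on $N^1(X)$.

\begin{lemma}\label{rr}
Let $\nu=2$. Let $L=kD+\delta$, with $\delta$ in a fixed bounded set and $k$ large, and put $\eta=D^2\delta$. Then
\begin{enumerate}
\item[(i)] $\vol(L)\le3k^2(1+C/k)\max(\eta,0)$;
\item[(ii)] if $L$ is integral, $6h^0(L)\ge3k^2\eta+3kD\delta^2+\kappa k/2-C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $L$ is big then $\eta>0$. Fujita approximation and the Khovanskii-Teissier inequality give $\vol(L)\le(LA^2)^3/(A^3)^2$ for ample $A$. Take $A=kD+\eta H/(D^2H)$. Then $A^3\ge3k^2\eta$ and $LA^2=3k^2\eta+O(k\eta)$.

(ii) By Riemann-Roch it suffices to bound $h^2(L)$. Fix a smooth very ample $S$ with $\delta+S$ ample for all $\delta$ in our set. Kodaira vanishing gives $h^2(L)=h^1(S,K_S+L|_S)$. Since $D|_S$ is big, there are $k_0$ and an effective divisor $Z$ on $S$ with $(k_0D+\delta)|_S-Z$ ample for all such $\delta$. For $k\ge k_0$ we get $h^1(S,K_S+L|_S)\le h^1(Z,(K_S+L)|_Z)$. This is bounded, because the degrees of $L$ on the components of $Z$ are bounded below.
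\end{proof}

\begin{lemma}\label{sesh}
Suppose that $D+M$ is big for every mobile $M$. Put $e=(3-\nu)/2$. Then there is $\Lambda$ such that $\epsilon(D_t;x)<\Lambda t^e$ for very general $x$ and all small $t>0$.
\end{lemma}
\begin{proof}
First let $\nu=1$. Choose an integral class $L=t^{-1}D_t+\delta$ with $\delta$ ample and bounded. Then $L^3\le C/t$ and $c_2L\ge\kappa/t$. Lemma \ref{count}, with $P$ a multiple of $L$, gives
$$L^3+\tfrac12c_2L=6h^0(L)\le\big(1+3/\epsilon(L;x)\big)^3L^3.$$
So $\epsilon(L;x)\le C$, and $\epsilon(D_t;x)\le Ct$.

Now let $\nu=2$, and put $K=t^{-1/2}$. Write classes as $kD+\delta$ with $H^2\delta=0$, and let $\eta=D^2\delta$. The ray of $D$ is irrational, since otherwise a multiple of $D$ would move by Lemma \ref{rr}.(ii). So nonzero integral classes with small $\delta$ have large $|k|$. We can thus fix $\ve>0$ such that every integral $L$ with $|\delta|\le\ve$ and $k>0$ satisfies
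\begin{equation}\label{basic}
6h^0(L)\ge3k^2\eta+\kappa k/4,\qquad\vol(L)\le4k^2\max(\eta,0),\qquad\kappa k\ge200.
\end{equation}
If $\eta<0$, then $L$ has no sections, and so $k|\eta|\ge\kappa/12$.

We claim that there is $b$ such that, for all large $K$, some integral $L$ has
\begin{equation}\label{point}
|\delta|\le\ve,\qquad0<k\le K,\qquad0\le\eta\le b/K.
\end{equation}
The region defined by these inequalities with $\ve/2$ in place of $\ve$ has volume at least $cb$. By averaging, some translate of it contains $n\ge cb$ lattice points. Order them by $k$, and let $(k_i,\eta_i)$ be the coordinates of the consecutive differences. If some $\eta_i\ge0$ we are done. Otherwise $\sum k_i\le K$, $\sum|\eta_i|\le b/K$ and $k_i|\eta_i|\ge\kappa/12$. Cauchy-Schwarz gives $(n-1)^2\kappa/12\le b$, which fails for large $b$. This proves the claim. Take $L$ as in \eqref{point}.

\emph{Case 1: $k\eta\ge\kappa/200$.} Then $k\ge cK$ and $\eta\ge c/K$. Put $P=\theta(kD+\eta H)$. By Lemma \ref{rr}.(i),
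$$\vol(L+P)\le3k^2\eta+Cb(\theta+1/k)k.$$
For a small fixed $\theta$ and large $K$, this is less than $6h^0(L)$. Lemma \ref{count} gives $\epsilon(P;x)\le3$. As $P-cKD_t$ is nef, $\epsilon(D_t;x)\le C/K$.

\emph{Case 2: $k\eta<\kappa/200$.} Let $M$ be the mobile part of $|L|$ and $Z$ the image of the associated map. Then $\deg Z\ge h^0(L)-3>\kappa k/50\ge\vol(L)$ by \eqref{basic}. So $\dim Z\le2$.

If $Z$ is a curve, then $M\equiv dS$ with $S$ mobile and $d\ge ck$. Thus $H^2S\le C$ and $D^2S\le b/K$. There are finitely many such classes $S$, and $D^2S>0$ for each of them by hypothesis. So this does not occur for large $K$.

Hence $Z$ is a surface, and the cycle $M^2$ contains at least $ck$ general fibers. Apply \eqref{hodge} to $M-(D^2M/D^2H)H$ to get
$$DM^2\le2(D^2M)(DHM)/(D^2H)\le Ck\eta.$$
Also $HM^2\le(H^2M)^2/H^3\le Ck^2$. The fiber through $x$ therefore has $D_t$-degree at most $C(\eta+tk)\le C/K$.
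\end{proof}

\subsection{Construction of a fibration}

\begin{lemma}\label{covered1}
If null curves cover $X$, then $D$ is semiample.
\end{lemma}
\begin{proof}
By Lemma \ref{covered} we may assume $\nu=1$. We show that $D$ is effective, using the family \eqref{family}.

If $\deg e\ge2$, then two members pass through a general point. Lemma \ref{twocurves}, with $A=D_t$ and $a=Ct$, gives a mobile $S$ with $D-cS$ pseudoeffective. Then $DSH=0$, and $D$ is proportional to $S$ by the Hodge index theorem.

Let $e$ be birational. If an $e$-exceptional divisor dominates $B$, then $B$ is covered by $D_B$-trivial curves, and $D_B$ is proportional to their class. Otherwise the image $M$ in $X$ of a very ample divisor on $B$ has degree zero on the general member of the family. So $D+M$ is not big. After the flops of Lemma \ref{mmp}, $M$ is semiample of numerical dimension two. By Lemma \ref{covered}, $D+M$ defines an elliptic fibration $f:X\to B'$, and $D=f^*D'$ by (K5).

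Let $A\subset B'$ be a general very ample curve and $S=f^{-1}(A)$. Then $K_S=f^*(A|_A)$, and Kodaira's canonical bundle formula gives $\chi(\OO_S)\le-K_{B'}A$. Hence $c_2\cdot f^*A=12\chi(\OO_S)\le-12K_{B'}A$. In the limit, $K_{B'}D'<0$. Resolve $B'$ and contract $K$-negative extremal rays orthogonal to $D'$. Such a ray exists at each stage, because $D'^2=0$ and $K\cdot D'<0$. We end with a ruling whose fibers are $D'$-trivial, so $D'$ is proportional to a fiber.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pos}]
By Lemma \ref{covered1}, a very general point $x$ lies on no null curve. We first find a mobile $M$ with $D+M$ not big. Suppose there is none. For small $t$, Lemma \ref{sesh} gives a curve $C\ni x$ with $D_t\cdot C<\Lambda t^e\mult_xC$. Define $s\in(0,t)$ by $D\cdot C=\Lambda s^e\mult_xC$. Since $e\le1$,
$$\Lambda s^e\le D_s\cdot C\le2\Lambda s^e\mult_xC.$$
Through a very general $y\in C$ there is a curve $C_y$ with $D_s\cdot C_y<\Lambda s^e\mult_yC_y$. It differs from $C$, because $\mult_yC=1$. Apply Lemma \ref{twocurves} with $A=D_s$ and $a=2\Lambda s^e$. As $D_s^3\ge cs^{2e}$, we get a mobile $S$ with $D_s-cS$ pseudoeffective. These $S$ have bounded degree. Letting $t\to0$, we find one with $D-cS$ pseudoeffective. Then $D+S$ is not big, a contradiction.

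Now apply Lemma \ref{mmp} to $M$. The resulting contraction does not map onto a surface, since its fibers would be null. So it maps onto $\PP^1$, and $(D|_F)^2=0$. Here $F$ is a $K3$ or abelian surface. If $D|_F$ were zero or proportional to a rational class, then $F$ would be covered by null curves.
\end{proof}

\section{Threefolds with an almost flat tangent bundle}\label{almostflat}

We write $S^{[j]}$ for the reflexive symmetric power. This section is devoted to the following theorem.

\begin{theorem}\label{flat}
There are absolute constants $q\in\mathbb N$ and $C_0$ with the following property. Let $Y$ be a model with full holonomy, let $\E$ be its tangent or cotangent sheaf, and let $L$ be a rational ample class with $1\le L^3\le2$. Suppose that
\begin{equation}\label{many}
\limsup_{k\to\infty}k^{-5}h^0\big(S^{[qk]}\E(kL)\big)\ge q^2/12.
\end{equation}
Then there is a pseudoeffective integral Weil divisor $M\not\equiv0$ with $M\cdot L^2\le C_0$.
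\end{theorem}

\subsection{Small Seshadri constants and foliations}
Let $P$ be a big $\Q$-divisor on a smooth projective variety $Z$ of dimension $n$, and let $z$ be very general. Let $B_z(a)$ be the common zero set of all $s\in H^0(kP)$, $k\ge1$, with $\mult_zs>ak$. The \emph{successive minima} are $\epsilon_i=\inf\{a:\operatorname{codim}_zB_z(a)<i\}$. The first is the \emph{width} $w=\sup\mult_zs/k$. Ambro-Ito \cite{AI} show that the last is the Seshadri constant $\epsilon$, defined by asymptotic separation of jets, and that
\begin{equation}\label{ai}
\epsilon_1\cdots\epsilon_n\le\vol(P).
\end{equation}
Clearly $\vol(P)\le w^n$.

\begin{lemma}\label{thin}
There is $C=C(n)$ such that either $w\le C\epsilon$, or there is a saturated subsheaf $0\ne\N\subsetneq\Omega_Z$ with the following properties.
\begin{enumerate}
\item[(a)] A very general $z$ lies on an irreducible subvariety $W$ whose tangent space at a general point is $\N^\perp$, and $\mult_Ws\ge\mult_zs-wk/2$ for all $s\in H^0(kP)$.
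\item[(b)] Let $\Gamma\subset Z$ be a smooth projective curve through a very general point, along which $\N$ is a subbundle. If the Harder-Narasimhan slopes of $\Omega_Z|_\Gamma$ lie in $[-\eta,\eta]$, then
$$-\deg\N|_\Gamma\le C\,(P\cdot\Gamma/w+\eta).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a large $\Lambda=\Lambda(n)$ and assume $w>\Lambda^n\epsilon$. Take the least $r$ with $\epsilon_{r+1}<\epsilon_r/\Lambda$. Put $b=\epsilon_r\ge\Lambda^{-n}w$ and $a=\epsilon_{r+1}$.

For $v\in T_zZ$ let $d(v)$ be the supremum, over $k$ and $s\in H^0(kP)$, of $1/k$ times the degree of the leading form of $s$ in the direction $v$. By Lemma \ref{diff}, $d(v)\le a'$ on the tangent cone of $B_z(a')$. So for $a'>\epsilon_i$ there are $n-i+1$ independent vectors with $d(v)\le a'$. On the other hand, counting monomials gives $\vol(P)\le n!\prod d(v_i)$ for every basis $v_i$. By \eqref{ai}, the vectors with $d(v)<b/n!$ therefore span a subspace $\F_z$ of dimension exactly $n-r$. The construction makes sense at the geometric generic point and is Galois invariant. It thus defines a saturated subsheaf $\F\subset T_Z$, and we set $\N=\F^\perp$.

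(a) Let $W\ni z$ be a component of $B_z(2a)$ of dimension $n-r$. Its tangent cone has support $\F_z$, and Lemma \ref{diff} gives
\begin{equation}\label{leaf}
\mult_Ws\ge\mult_zs-2ak.
\end{equation}
Let $y\in W$ be very general, and let $W'\ni y$ be a component of $B_y(2a)$ of dimension $n-r$. By \eqref{leaf}, $W'\subset B_z(4a)$. Since $4a<b$, the variety $W$ is a component of $B_z(4a)$, and $y$ lies on no other component. So $W'=W$ and $T_yW=\F_y$.

(b) Work on $\Gamma$. Let $\N/\N'$ be the last Harder-Narasimhan quotient of $\N$, of slope $-\sigma$. We may assume $\sigma>0$. Then $\mu_{\max}(\N')\le\eta$ and $\mu_{\max}(\Omega_Z/\N)\le n\sigma+2n\eta$. Filter the trivial bundle $H^0(kP)\otimes\OO_\Gamma$ by the order of vanishing in $Z$ at the moving point. Refine this filtration by the flag $\N'\subset\N\subset\Omega_Z$. The graded pieces inject into the bundles
$$S^{d_1}\N'\otimes S^{d_2}(\N/\N')\otimes S^{d_3}(\Omega_Z/\N)\otimes\OO(kP).$$
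Their ranks count the leading monomials of sections at a very general $z\in\Gamma$, in coordinates adapted to the flag. Here the leading monomial has least total degree, then greatest $d_2+d_3$, then greatest $d_3$, and remaining ties are broken lexicographically. The degrees of the pieces add up to zero. Letting $k\to\infty$ gives
$$\sigma\bar d_2\le(n\sigma+2n\eta)\bar d_3+\eta w+P\cdot\Gamma,$$
where bars denote averages over the Okounkov body of this valuation \cite{LM}.

By \eqref{leaf}, $\bar d_3\le2a$. A vector $v\in\N'^\perp\setminus\F_z$ has $d(v)\ge b/n!$. So the maximum of $d_2+d_3$ on the body is at least $b/n!$, and by convexity $\bar d_2+\bar d_3\ge b/(n+1)!$. For $\Lambda$ large we obtain $\sigma b\le C(\eta w+P\cdot\Gamma)$, which proves (b).
\end{proof}

\subsection{Subsheaves on the frame bundle}
Let $Y$ and $\E$ be as in Theorem \ref{flat}, and let $U=Y_{\rm reg}$. Let $Z_0\to Y$ be a resolution that is an isomorphism over $U$. Extend $\E|_U$ to a vector bundle on $Z_0$, and twist it by a large multiple of the exceptional divisor. Let $Z_1$ be its projective bundle of quotients, with tautological class $\xi$. Then
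$$H^0(Z_1,j\xi+kL)=H^0\big(Y,S^{[j]}\E(kL)\big)=:H_{j,k}.$$
Indeed, $\E$ embeds in a sum of three line bundles on $Y$, so the pole orders of sections along exceptional divisors are $O(j)$.

Let $Z_2=\PP(\xi_1\oplus\xi_2)\to Z_1\times Z_1$, with tautological class $\zeta$. The dimensions of $Z_0,Z_1,Z_2$ are $3,5,11$. They map to $Y^m$, where $m=1,1,2$ respectively. Let $Z_i^\circ$ be the part over $U^m$, with the two distinguished sections removed when $i=2$. Thus $Z_2^\circ$ consists of pairs $(v_1,v_2)$ of nonzero vectors of $\E^*$ up to a common scalar. It is open in $\PP(\E_1\oplus\E_2)$, and $\C^*$ acts on it by scaling $v_2$.

Let $0\ne\N\subsetneq\Omega_{Z_i}$ be saturated. Over $U^m$, and modulo the tautological classes, we can write $-\det\N=\sum_{l=1}^m\mathrm{pr}_l^*M_l$ for Weil divisors $M_l$ on $Y$.

\begin{lemma}\label{frame}
The $M_l$ are pseudoeffective. Suppose that they are numerically trivial. Then $i\ne0$. If $i=1$, then $\N^\perp$ contains the tangent spaces of the fibers over $U$. If $i=2$, it contains the tangent spaces of the $\C^*$-orbits.
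\end{lemma}
\begin{proof}
Write $Z_i^\circ=\Fr^m/G_0$, where $G_0\subset SL_3^m$ has Lie algebra $\mathfrak g_0$. Let $\F\subset T_{\Fr^m}$ be the inverse image of $\N^\perp$. With $\mathfrak g=\mathfrak{sl}_3$, there is an exact sequence
\begin{equation}\label{atiyah}
0\to\mathfrak g^m\otimes\OO\to T_{\Fr^m}\to\C^{3m}\otimes\OO\to0.
\end{equation}
Let $\F'\subset\mathfrak g^m\otimes\OO$ and $\F''\subset\C^{3m}\otimes\OO$ be the induced subsheaves. Their Pl\"ucker coordinates are sections of $-\det\F'$ and $-\det\F''$. The sum of these two classes is the pullback of $\sum\mathrm{pr}_l^*M_l$. The direct image of $\OO_{\Fr}$ is a sum of tensor bundles, so each $M_l$ is pseudoeffective by (K3).

Now let the $M_l$ be numerically trivial, hence torsion. Regular functions on $\Fr^m$ are constant, so nonzero sections of torsion bundles vanish nowhere. It follows that both determinants are trivial and that the Pl\"ucker coordinates are constant. So outside codimension two, $\F'=\mathfrak h\otimes\OO$ and $\F''=\mathfrak u\otimes\OO$ for $G_0$-invariant subspaces $\mathfrak h\supset\mathfrak g_0$ and $\mathfrak u$. For $i=0$ this contradicts the irreducibility of $\C^3$.

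Let $i\ge1$. We claim that $\mathfrak h\ne\mathfrak g_0$. This is clear if $\mathfrak u=0$. Otherwise some element of $\mathfrak u$ has a nonzero component $u\in\C^3$, say in the first factor. The sheaf $\F$ lifts this element to a section of $T_{\Fr^m}/(\mathfrak h\otimes\OO)$, which extends across codimension two. Let
$$\alpha\in H^1(\Fr,\OO)\otimes\mathrm{Hom}(\C^3,\mathfrak g)$$
be the class of \eqref{atiyah} for one factor. Restricting to $\Fr\times\{\mathrm{pt}\}$, we find that $\alpha(u)$ lies in $H^1(\Fr,\OO)\otimes(\mathfrak h\cap\mathfrak g)$.

Now $\alpha$ is the Atiyah class of $T_U$, viewed as an $SL_3$-invariant element. It is nonzero, since a holomorphic connection on $T_U$ would extend over the orbifold locus and force $\hc=0$. Computing it from local unimodular coordinates shows that it takes values in the symmetric trace-free tensors, that is, in the divergence-free quadratic vector fields on $\C^3$. These form an irreducible representation, so the components of $\alpha$ span it. Differentiation along $u$ maps this representation onto $\mathfrak g$: integrate a trace-free linear field along $u$, and correct the divergence by a field that is constant along $u$. Hence $\mathfrak h$ contains the factor $\mathfrak g$, which proves the claim.

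So $\mathfrak h/\mathfrak g_0$ is a nonzero $G_0$-invariant subspace of the tangent space to the fiber. For $i=1$ that tangent space is irreducible. For $i=2$ it is $(\C^3\oplus\C^3)/\C(v_1,v_2)$. If the subspace contains $(x_1,x_2)$ with $x_1\notin\C v_1$, apply an element of $G_0$ that fixes $v_1$, sends $x_1$ to $x_1+v_1$, and is trivial on the second factor. The case $x_2\notin\C v_2$ is symmetric. In all cases the subspace contains $(v_1,0)$, the direction of the $\C^*$-orbit.
\end{proof}

\subsection{A Wronskian estimate}

\begin{proof}[Proof of Theorem \ref{flat}]
All constants in this proof are absolute, and $k$ is large and divisible. Suppose that no $M$ exists, for a constant $C_0$ to be fixed in Step 1. We will bound $q$. Consider the classes
$$P_0=L,\qquad P_1=q\xi+2L,\qquad P_2=q\zeta+L_1+L_2$$
on $Z_0,Z_1,Z_2$, with widths $w_i$. By \eqref{many} and Lemma \ref{lps}, $\vol(q\xi+L)$ and $\vol(P_1)$ are comparable to $q^2$. Since $L$ is nef, $\vol(\theta q\xi+L)\ge c\theta^5q^2$ for $0<\theta\le1$. From $H^0(kP_2)=\bigoplus_jH_{j,k}\otimes H_{qk-j,k}$ we deduce
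\begin{equation}\label{big}
w_2^{11}\ge\vol(P_2)\ge cq^5.
\end{equation}
In particular all three widths are at least $c$.

\emph{Step 1: if Lemma \ref{thin} yields a subsheaf $\N$ on $(Z_i,P_i)$, then all $M_l\equiv0$.}
Take a very general complete intersection curve $\Gamma_0\subset U$ for $L$, on which $T_Y$ is semistable. Consider the part of $Z_i$ over $\Gamma_0$, or over $\Gamma_0\times\{y\}$ when $i=2$, with fiber class $f$. There the tautological classes are nef, and all their top intersection products vanish. Let $\Gamma$ be a very general complete intersection curve for the sum of $\delta f$ and the tautological classes. (For $i=0$ take $\Gamma=\Gamma_0$.) After division by $f\cdot\Gamma$, the tautological classes have degree $O(\delta)$ on $\Gamma$. By the Euler sequences, all slopes of $\Omega_{Z_i}|_\Gamma$ are then also $O(\delta)$. Letting $\delta\to0$ in Lemma \ref{thin}.(b) gives $M_1L^2\le CL^3/w_i$, and likewise for $M_2$. Choose $C_0$ larger than this bound. The $M_l$ are pseudoeffective, so they are numerically trivial.

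By Lemma \ref{frame}, the case $i=0$ cannot occur. Hence $L$ has Seshadri constant at least $c$ at a very general point $y$.

\emph{Step 2: $w_1\le Cq^{2/5}$.}
In the first alternative of Lemma \ref{thin} this follows from $\vol(P_1)\le Cq^2$. In the second, $W$ contains the fiber over a very general $y$, by Lemma \ref{frame}. So some $\sigma\in H^0(k_0P_1)$, viewed as a section of a vector bundle on $U$, vanishes at $y$ to order $l\ge w_1k_0/4$. After taking a power, we may choose $\sigma_0\in H^0(k_0P_1)$ with $\sigma_0(y)\ne0$.

Apply Lemma \ref{lps} to the subsheaf generated by $H_{qk,k}$. It shows that there are $cq^2k^2$ sections $\tau\in H_{qk,k}$ with independent values at $y$. Let $u$ run over sections of $kL$ whose jets at $y$ are the monomials of degree less than $ck$. Let $a$ run over the multiples of $\lceil ck/l\rceil$ in $[0,k/k_0]$. The products $\sigma^a\sigma_0^{k/k_0-a}\tau u$ have linearly independent leading terms at $y$. There are at least $cw_1q^2k^5$ of them. They lie in $H_{2qk,4k}$, which has dimension at most $Cq^2k^5$. So $w_1\le C$ in this case.

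A section in $H_{j,k}$ with $j\le qk$ can be raised to a power and multiplied by a section of the same power of $(qk-j)\xi+kL$. Its multiplicity at a very general point is therefore at most $w_1k$. Choosing bases with distinct leading monomials, we obtain
\begin{equation}\label{product}
\mult_{(p_1,p_2)}s\le2w_1k\qquad\text{for }0\ne s\in H_{j_1,k}\otimes H_{j_2,k},\quad j_1,j_2\le qk.
\end{equation}
Here each of $p_1,p_2\in Z_1$ is very general, and they may coincide.

\emph{Step 3: the Seshadri constant of $P_2$ is at most $Cq^{2/5}$.}
Suppose that $kP_2$ separates $J$-jets at a general point, and let $n=\binom{J+11}{11}$. Choose an $n$-dimensional space of sections that does so. Its Wronskian $\mathcal W$ is a nonzero section of the determinant of the jet bundle, which is $nkP_2$ plus a nonnegative multiple of $K_{Z_2}$. On $Z_2^\circ$ we have $K_{Z_2}=-6\zeta$. Hence the components of $\mathcal W$ for the $\C^*$-action lie in spaces $H_{j_1,nk}\otimes H_{j_2,nk}$ with $j_1+j_2\le qnk$.

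For $\lambda\in\C^*$ let $\Delta_\lambda=\{(v,\lambda v)\}\subset Z_2^\circ$. It is a copy of $Z_1^\circ$, and its conormal bundle is an extension of $\E(-\xi)$ by $\Omega_U$. By Lemma \ref{lps}, the number of conditions for a section of $kP_2$ to vanish to order $2J$ along $\Delta_\lambda$ is at most
$$\sum_{a+b<2J}h^0\big(U,\ S^a\Omega_U\otimes S^b\E\otimes S^{qk-b}\E(2kL)\big)\le CJ^6q^2k^5.$$
If $J\ge C'q^{2/5}k$, this is less than $n/2$. Then our space has a basis half of whose members vanish to order $2J$ along $\Delta_\lambda$. So $\mathcal W$ has multiplicity at least $nJ/2$ at every point of $\Delta_\lambda$. This holds for all $\lambda$, so each component of $\mathcal W$ has that multiplicity along the diagonal of $Z_1\times Z_1$. By \eqref{product}, $J\le4w_1k$. Step 2 now gives the assertion.

\emph{Step 4.} Apply Lemma \ref{thin} to $P_2$. In the first alternative, $w_2\le Cq^{2/5}$ by Step 3. In the second, $W$ contains a very general $\C^*$-orbit. Some section of $kP_2$ then has multiplicity at least $w_2k/4$ along that orbit, and so do its components. By \eqref{product}, $w_2\le8w_1\le Cq^{2/5}$. In both cases \eqref{big} gives $q^5\le Cq^{22/5}$, which is false for large $q$.
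\end{proof}

\section{Classes orthogonal to the second Chern class}\label{null}

In this section we prove Theorem \ref{main2}.(i). Until the end of Proposition \ref{nu1}, $D$ is a nef class on a model $Y$ such that
\begin{equation}\label{standing}
\hc\cdot D=0,\quad\text{and either $\nu=2$, or $\nu=1$ and the ray of $D$ is irrational.}
\end{equation}

\subsection{Reduced pairs}
Call $(Y,D)$ \emph{reduced} if no sequence of null steps starting at $Y$ contains a divisorial contraction. Every pair can be made reduced by null steps.

\begin{lemma}\label{reduced}
Let $(Y,D)$ be reduced, and let $S\in|2H|$ be very general.
\begin{enumerate}
\item[(i)] If $E$ is effective and $D^2E=0$, then $DE^2\ge0$.
\item[(ii)] $DHE>0$ for every prime divisor $E$.
\item[(iii)] $S$ contains no null curve. In particular $D|_S$ is ample if $\nu=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{mmp} to $E$. Only flops occur. In (i), $D\cdot E$ lies in $\NE\cap D^\perp$, which gives the claim. If $DHE=0$, then all curves in $E$ are null, so $E$ becomes nef. By the Hodge index theorem $D$ is then proportional to $E$ and $D^2=0$. This contradicts \eqref{standing}.

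An irreducible curve imposes at least three conditions on $|2H|$. If (iii) fails, there is thus a three-dimensional family of null curves, and hence a one-dimensional family through some point. On a smooth total space of the latter, $D$ is orthogonal to the fibers and to a horizontal curve. So $D$ is numerically trivial on the surface swept out, contradicting (ii).
\end{proof}

\begin{lemma}\label{nef}
If $N$ is a class with $N|_S$ nef, then $\vol(N)\ge N^3$. If in addition $N$ is rational, not big, and $N^3=0$, then $N$ is nef.
\end{lemma}
\begin{proof}
By continuity we may assume $N$ rational. Let $\hat h^i$ be the asymptotic cohomological functions. Restrict $jN+lS$ to $S$ for $l\ge1$. The higher cohomology of these nef bundles on $S$ is $O(j)$ for $l=O(j)$. Hence $\hat h^2$ and $\hat h^3$ vanish at $N+\delta S$ for all $\delta\ge0$, and $\hat h^1(N+\delta S)\le\hat h^1(N)$. In particular $\vol(N)=N^3+\hat h^1(N)$. Under the additional hypotheses, all higher $\hat h^i(N+\delta S)$ vanish for all $\delta\ge0$. By \cite[Theorem 4.1]{dFKL}, $N+\delta S$ is then ample for rational $\delta>0$.
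\end{proof}

\subsection{Sections of symmetric powers}
Let $L_t$ be the positive multiple of $D_t$ with $L_t^3=3/2$.

\begin{proposition}\label{sections}
Let $(Y,D)$ be reduced.
\begin{enumerate}
\item[(i)] If $\nu=2$, then $\hc\in\R D^2$. If $\nu=1$, then $\hc=D\cdot A$ for some class $A$.
\item[(ii)] For one of the two choices of $\E$ and all small $t$, condition \eqref{many} holds for all rational $L$ close enough to $L_t$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a reflexive sheaf $\G$ on $Y$, the sheaf $\mathcal Ext^1(\G,\OO_Y)$ has finite length and the higher $\mathcal Ext$ sheaves vanish. Serre duality gives
$$\chi(\G)+\chi(\G^*)=h^0\big(\mathcal Ext^1(\G,\OO_Y)\big)\ge0.$$
So we can choose $\E$ such that $\G_j=S^{[j]}\E$ has $\chi(\G_j)\ge0$ for infinitely many factorials $j$. For rational $N$, put
$$h_i(N)=\limsup12j^{-5}h^i(\G_j(jN))$$
along these $j$. We state estimates for real classes as well. They then hold, up to an arbitrarily small error, for all sufficiently close rational classes.

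On a general very ample surface $S'$, orbifold Riemann-Roch gives, for Cartier divisors $N'$ of size $O(j)$,
\begin{equation}\label{rrS}
\chi(S',\G_j(N'))=\tfrac14j^2N'^2S'-\tfrac1{24}j^4\,\hc S'+O(j^3).
\end{equation}
Write a multiple of $N$ as a difference of very ample divisors, and sum the restriction sequences. We obtain $\chi(\G_j(jN))=\chi(\G_j)+\frac1{12}j^5(N^3-\frac12\hc N)+O(j^4)$. Therefore
\begin{equation}\label{lower}
h_0(N)\ge N^3-\tfrac12\hc N-h_2(N).
\end{equation}

Choose a finite Galois cover $\tilde S\to S$ on which the reflexive pullback of $\E|_S$ is locally free. Let $\PP_S\to\tilde S$ be its projective bundle, with tautological class $\xi$. We have $h^2(\G_j(jN))\le\sum_{l\ge1}h^1(S,\G_j(jN+lS))$. Fujita vanishing on $\PP_S$ therefore shows that
\begin{equation}\label{vanish}
h_2(N)=0\quad\text{if $\xi+N$ is ample on $\PP_S$.}
\end{equation}

\emph{The case $\nu=2$.} Since $D|_S$ is ample, we can fix $s$ with $\xi+sD$ ample. Suppose $\hc\notin\R D^2$. Choose $\beta$ with $D^2\beta<0$ and $3s^2D^2\beta>\frac12\hc\beta$. For small $\eta>0$, \eqref{lower} gives $h_0(sD+\eta\beta)>0$. By (K3), $sD+\eta\beta$ is pseudoeffective. This contradicts $D^2\beta<0$ and proves (i). For small $t$, \eqref{vanish} applies to $L_t/q$, and $\hc L_t=O(t^{2/3})$. So $h_0(L_t/q)>q^{-3}$, which is (ii).

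\emph{The case $\nu=1$.} Let $\beta$ be any class with $D\cdot\beta=0$ in $N_1(Y)$. We proceed in four steps.

\emph{Step 1: for $C\le s\le s'$, where $C$ depends on $\beta$,}
\begin{equation}\label{slide}
h_2(\beta+sD_t)\le h_2(\beta+s'D_t)+Cs't.
\end{equation}
Let $A$ be a rational ample class and $N$ a rational class with $NA^2>0$. Let $S'\in|mA|$ be general, with $m$ large, and let $N'=jN+lS'$ with $0\le l=O(j)$. The proof of Lemma \ref{lps}, carried out on $S'$, gives
$$h^0(S',\G_j(N'))\le\tfrac14mj^2(N'A^2)^2/A^3+O(j^3).$$
Also $h^2(S',\G_j(N'))=0$ for large $j$, by semistability. With \eqref{rrS} this bounds $h^1(S',\G_j(N'))$. Summing over $1\le l\le j\sigma/m$ yields
$$h_2(N)\le h_2(N+\sigma A)+\sigma\Big(3\frac{(NA^2)^2}{A^3}-3N^2A+\tfrac12\hc A\Big).$$
The bracket is unchanged when a multiple of $A$ is added to $N$. For $A=D_t$ and $N=\beta$ it is $O(t)$. This proves \eqref{slide}.

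\emph{Step 2.} Let $A_t$ be a rational class very close to $D_t$. Let $\Gamma_t\subset S$ be cut out by a very general member of a very ample system $|m_tA_t|$. Put $\mu_t=\mu_{\min}(\E|_{\Gamma_t})/m_t\le0$. \emph{We claim that $\mu_t\to0$.}

Suppose that $\mu_t\le-c$ along a sequence. Take $N=(\delta/t)A_t$ for a small fixed $\delta>0$. Since $\xi+CH$ is ample, \eqref{vanish} and \eqref{slide} give $h_2(N)\le C$. So $h_0(N)\ge N^3-C$, while $N^3\to\infty$.

On the other hand, $N\cdot\Gamma_t\le C\delta m_t$ and $\mu_{\max}(\E|_{\Gamma_t})\le Cm_t$. Let $\mathcal Q$ be the last Harder-Narasimhan quotient of $\E|_{\Gamma_t}$. For small $c'$ and $\delta$, the graded pieces of $\G_j(jN)|_{\Gamma_t}$ of degree at least $(1-c')j$ in $\mathcal Q$ have only negative slopes. They form a quotient whose rank is a fixed fraction $c''>0$ of $\rk\G_j$. As $\Gamma_t$ contains a very general point of $Y$, the global sections of $\G_j(jN)$ generate a subsheaf of rank at most $(1-c'')\rk\G_j$. Lemma \ref{lps} gives $h_0(N)\le(1-c'')N^3$, a contradiction.

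\emph{Step 3: for each $\delta>0$, the class $R_k=\xi+\beta+\delta H+kD$ is ample on $\PP_S$ for large $k$.}
Let $W\subset\PP_S$ be a subvariety of dimension $n$. We show that $R_k|_W$ is big for large $k$. If $W$ does not dominate $S$, this follows from Lemma \ref{reduced}.(iii). Otherwise use Siu's criterion \cite[2.2.15]{La} for the difference of the nef classes $R_k+CH$ and $CH$. The expression $(R_k+CH)^nW-n(R_k+CH)^{n-1}CHW$ is affine in $k$, with leading coefficient
$$n\big(D\xi^{n-1}W+(n-1)\delta DH\xi^{n-2}W\big).$$
The second term is positive. The first is the limit of $\Gamma_t\xi^{n-1}W/m_t$, which is nonnegative by Step 2. So $R_k|_W$ is big for large $k$.

By Noetherian induction $R_k$ is nef for large $k$. Apply this with $\delta/2$, and take a convex combination with a small weight on the ample class $\xi+\beta+CH$. This gives ampleness.

\emph{Step 4.} Put $N_t=\beta+L_t/q$. Here $L_t$ is comparable to $t^{-2/3}D_t$. Use \eqref{slide} with $s'=\delta/t$, together with Step 3 and \eqref{vanish}. As $\delta$ is arbitrary, $h_2(N_t)\to0$. So \eqref{lower} gives
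$$h_0(N_t)\ge\tfrac32q^{-3}+\beta^3-\tfrac12\hc\beta-o(1).$$
For $\beta=0$ this is (ii). Lemma \ref{lps} with $A=L_t$ gives $h_0(N_t)\le\frac32q^{-3}+o(1)$. Hence $\beta^3\le\frac12\hc\beta$ on the kernel of the form $D\cdot x\cdot y$. Taking $\beta$ small, we see that $\hc$ vanishes on this kernel. This is (i).
\end{proof}

Combining this with Theorem \ref{flat}, we obtain the following. If $(Y,D)$ is reduced and $Y$ has full holonomy, then for every small $t$ there is a pseudoeffective integral Weil divisor $M_t\not\equiv0$ with
\begin{equation}\label{Mt}
D^2M_t\le Ct^{2/3}\quad\text{if }\nu=2,\qquad\qquad DHM_t\le Ct^{1/3}\quad\text{if }\nu=1.
\end{equation}

\subsection{Rationality}
Say that $D$ \emph{comes from a torus} if, after null steps, it is pulled back by a birational morphism onto a quotient $A/G$ as in (K2). This holds if $\hc=0$.

\begin{proposition}\label{nu2}
If $\nu=2$, then null curves cover $Y$ or $D$ comes from a torus.
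\end{proposition}
\begin{proof}
By induction on the Picard number we may assume that $(Y,D)$ is reduced. By (K4) we may assume that $Y$ has full holonomy, since in the product case the curves $E$ are null. By Proposition \ref{sections}, $D^2$ is proportional to the rational class $\hc$.

Observe first that null curves cover $Y$ if there is a semiample divisor $M\not\equiv0$ with $D^2M=0$. Indeed, \eqref{hodge} gives $DM^2=0$ and $D\cdot M\in\R D^2$. If $M$ maps $Y$ onto a surface, the general fibers are null. Otherwise the general fiber $F$ is a possibly singular $K3$ surface or an abelian surface. The class $D|_F$ has square zero, and a multiple of it pairs rationally with all divisors restricted from $Y$. By the Hodge index theorem these span a nondegenerate subspace, which contains $D|_F$. So $D|_F$ is proportional to a rational class, and null curves cover $F$.

Suppose that some prime divisor $E$ has $D^2E=0$. Then $DE^2=0$ and $D\cdot E\in\R D^2$, by \eqref{hodge} and Lemma \ref{reduced}. For large $s$ the classes $sD\pm E$ are ample on $S$ and not big. Lemma \ref{nef} gives $E^3=0$. The Hodge index theorem on a resolution of $E$ now shows that $E|_E\equiv\lambda D|_E$ for some $\lambda$. If $\lambda\ge0$, then $E$ is nef, hence semiample, and we are done.

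If $\lambda<0$, then $D'=D+E/|\lambda|$ is nef and trivial on $E$. Its square is a positive multiple of $D^2$, and $D'^3=\hc D'=0$. The pair $(Y,D')$ is not reduced, by Lemma \ref{reduced}.(ii). So the proposition holds for it by induction. If $D'$ comes from a torus $A$, then it is a semipositive Hermitian form of rank two whose square is proportional to a rational class. Its kernel is therefore tangent to an elliptic curve in $A$. In either case $Y$ is covered by $D'$-trivial curves, and the general one is null.

Finally suppose that there is no such $E$. The form $D^2$ takes discrete values on Weil divisors. So \eqref{Mt} gives a pseudoeffective divisor $M\not\equiv0$ with $D^2M=0$. By (K6), $M$ is movable. Thus $M|_S$ is nef, and $DM^2=0$ by \eqref{hodge}. As before $M^3=0$. By Lemma \ref{nef}, $M$ is nef, and by (K1) it is semiample.
\end{proof}

\begin{proposition}\label{nu1}
If $\nu=1$, then $D$ comes from a torus or its rational span $V$ contains a nonzero rational nef class.
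\end{proposition}
\begin{proof}
We may assume that $(Y,D)$ is reduced and that $D$ does not come from a torus. Write $Q(x,y)=Dxy$ and $Q(x)=Q(x,x)$. By Lemma \ref{reduced}, $Q(x)\ge0$ for pseudoeffective $x$, and $Q(x)>0$ for big $x$. Also, if $Q(x,H)>0$, then $sD+x$ is ample on $S$ for large $s$. Indeed it is big on $S$, and the finitely many curves on which it is not positive are not null.

We claim that the cubic form vanishes on $V$. In the product case of (K4), $V$ is orthogonal to $E$. So it is pulled back from the $K3$ factor, and the claim is clear. Assume then that $Y$ has full holonomy. The span of the classes $M_t$ with $t\le t_0$ is independent of $t_0$ when $t_0$ is small. Call it $V'$.

A limit of the classes $M_t/(H^2M_t)$ is pseudoeffective and orthogonal to $DH$. By (K6) and Lemma \ref{reduced}.(ii) it is movable. By the Hodge index theorem it is proportional to $D$. Thus $D\in V'$.

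Let $Y'$ be any model obtained from $Y$ by null flops. It is also reduced, so $\hc(Y')=Q(A,\cdot)$ for some $A$. Since $CH\pm A$ is ample on $Y$, we have $|\hc(Y')M_t|\le C\,DHM_t\to0$. As $\hc(Y')$ is rational, it vanishes on $V'$.

Suppose that $Q(x)>0$ for some $x\in V'$, and choose the sign so that $Q(x,H)>0$. By Lemma \ref{nef}, $sD+x$ is big for large $s$. Represent it by an effective divisor, and make it nonnegative on all null curves by the flops of Lemma \ref{mmp}. Each component $E$ of this divisor has $Q(E)\ge0$ and $Q(E,H)>0$, so $Q(x,E)>0$. Hence $sD+x$ is big on $E$ for larger $s$. It is then negative on only finitely many curves, none of them null. Increasing $s$ again makes it nef. The big nef class $(s+1)D+x\in V'$ is orthogonal to $\hc$. By (K2) its contraction maps onto a torus quotient, and $D$ descends to it. This was excluded.

So $Q$ is negative semidefinite on $V'$. Since $V'$ is spanned by classes with $Q\ge0$, the form $Q$ vanishes on $V'$. The rational subspace $\{y\in V':y\cdot V'\cdot V'=0\}$ therefore contains $D$, and hence $V$. This proves the claim.

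The radical of the form $H\cdot x\cdot y$ on $V$ is rational and has dimension at most one. So it does not contain $D$, and there is $x\in V$ with $Q(x,H)>0$. Choose a rational $N\in V$ close to $sD+x$, with $N|_S$ ample. Then $N^3=0$ and $Q(N)=0$, so $N$ is not big. By Lemma \ref{nef}, $N$ is nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}.(i)]
The nef classes orthogonal to $c_2(X)$ form a face of the nef cone. If it is zero, let $B_0$ be a point. Otherwise take $D$ in its relative interior. It suffices to show that $D$ is semiample. Indeed, the face then consists of the nef classes that vanish on the curves contracted by $D$. These are pullbacks, by (K5) or by the base point free theorem.

If $D$ is big or spans a rational ray, use (K1). So assume \eqref{standing}. If $\nu=1$, the face is the ray of $D$, by the Hodge index theorem. The rational span of $D$ is orthogonal to $c_2(X)$, so the second alternative of Proposition \ref{nu1} is impossible. If $\nu=2$ and null curves cover $X$, use Lemma \ref{covered}. There remains the case where $D$ comes from a torus quotient $A/G$.

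Let $A_0\subset A$ be the largest abelian subvariety on which $D$ is trivial. Then $D$ descends to $T=(A/A_0)/G$, and $A/G\to T$ contracts every null curve. Going back through the null steps, we see that $X\to T$ is a morphism. Let $N$ be the pullback of an ample class on $T$. The number $c_2\cdot N$ is the same on $X$ and on a crepant resolution of $A/G$, because it is computed on birational minimal surfaces. By (K2) it equals $\sum e_ZN\cdot Z$. Letting $N$ tend to $D$ shows that all the curves $Z$ are null. Hence $c_2(X)\cdot N=0$. Since $D$ is interior to the face, $D-\ve N$ is nef. So $D$ is the pullback of an ample class on $T$.
\end{proof}

\section{The cone conjecture}\label{cone}

\subsection{Reduction over a base}
We need the relative cone conjecture modulo pullbacks, and not only modulo relative numerical equivalence.

\begin{lemma}\label{relative}
Let $f:X\to B$ be a contraction with $\dim B>0$. There are semiample divisors $P_1,\dots,P_r$ on $X$, none numerically trivial over $B$, such that every rational ample class has the form
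$$\gamma^*\Big(\sum b_jP_j\Big)+f^*A,\qquad b_j\ge0,\quad\gamma\in\Aut(X/B),\quad A\in N^1(B).$$
\end{lemma}
\begin{proof}
We first work in $N^1(X/B)$. Extending \cite{Ka}, Li \cite{Li} proved that in relative dimension at most two there is a rational polyhedral cone of relatively movable effective classes whose translates under $\mathrm{Bir}(X/B)$ contain all rational classes of that kind. Divide it into finitely many rational cells on which the minimal models are constant \cite[Theorem 2.6]{LZ}. For each cell that meets a translate of the relative ample cone, fix one translate of the cell lying in the relative nef cone. A birational self-map taking an ample class to a nef class is an automorphism. So the $\Aut(X/B)$-translates of these cells contain all rational relatively ample classes. By (K1), their generators lift to semiample divisors $P_j$.

It remains to handle the quotient $\Lambda$ of the space of $f$-numerically trivial classes by $f^*N^1(B)$. If $f$ is birational then $\Lambda=0$. Assume $\dim B\le2$.

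A vertical $\Q$-divisor $V$ such that $\pm V$ are relatively movable is a pullback. To see this, subtract a pullback so that over each prime divisor of $B$ it is effective and misses a component. Then apply the negativity lemma \cite[Lemma 3.3]{Bi}, first to $-V$ and then to $V$. In particular $\Lambda$ injects into $\mathrm{Pic}^0(X_\eta)\otimes\R$, where $X_\eta$ is the generic fiber. So we may assume that $X_\eta$ is a torsor under an abelian variety $J$. For a class $x$ let $\phi_x(\tau)=(\tau^*x-x)|_{X_\eta}$. This is additive in the rational points $\tau$ of $J$, and it is an isogeny when $x$ is an ample divisor.

Let $L$ be an $f$-numerically trivial divisor. After replacing $L$ by a multiple, there is a translation $\tau$ with $\tau^*H\sim H+L+V$ and $V$ vertical. Passing to a power, we may assume that $\tau$ preserves every vertical prime divisor. Then $(\tau^n)^*H=H+nV$ in $N^1(X/B)$ for all $n\in\mathbb Z$. So $\pm V$ are relatively movable, and $V$ is a pullback. Thus $\tau$ fixes a relatively ample class. It is an automorphism, and a power of it acts trivially on $N^1(X/B)$. In this way we obtain $\dim\Lambda$ independent translations $\tau_l\in\Aut(X/B)$ acting trivially on $N^1(X/B)$.

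If $x=\sum b_jP_j$ is rational and relatively ample, then the $\phi_x(\tau_l)$ form a basis of $\Lambda$. Using the $\tau_l$, we can bring any class equivalent to $x$ over $B$ to the form $x+\sum\theta_l\phi_x(\tau_l)$ modulo pullbacks, with $0\le\theta_l\le1$. This is a convex combination of the classes $\tau_I^*x$, where $\tau_I=\prod_{l\in I}\tau_l$. So it suffices to add the $\tau_I^*P_j$ to our list.
\end{proof}

\subsection{Proofs of the main theorems}
Call a nef class $D$ \emph{tame} if there are semiample divisors $P_1,\dots,P_r$, automorphisms $\gamma_i$ and numbers $b_{ij}\ge0$ such that
$$x_i=\gamma_i^*\sum_jb_{ij}P_j\to D\qquad\text{and}\qquad x_i-D\text{ is nef.}$$

\begin{lemma}\label{tame}
Every nef class $D$ on $X$ is tame. If $\dim B_0\le1$, every nef class is semiample.
\end{lemma}
\begin{proof}
Semiample classes are tame, so assume that $D$ is not semiample.

Let $c_2\cdot D>0$. Perform the flops of Proposition \ref{pos}, and choose rational $x_i\to D$ with $x_i-D$ ample. By Lemma \ref{relative},
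$$x_i=\gamma_i^*\sum b_{ij}P_j+a_iF.$$
The classes $\gamma_i^*P_j|_F$ are integral, nef and nonzero. Suppose that some $b_{ij}$ stayed above $c$ along a subsequence. These classes would then be bounded, and $D|_F$ would dominate a multiple of one of them in the nef order. Since $(D|_F)^2=0$, it would be proportional to that class, which is impossible. So $b_{ij}\to0$ for all $j$.

Automorphisms preserve $c_2$, so $a_i\,c_2F\to c_2D$. Hence $a_i\to a>0$, and $D-aF$ is nef and orthogonal to $c_2$. Consequently there were no flops, since the last flopped curve would be null and positive for $F$. Thus $D$ is tame. Moreover $D-aF$ spans an irrational ray, so $\dim B_0\ge2$.

Let $c_2\cdot D=0$. Then $D$ is pulled back from $B_0$, and again $\dim B_0\ge2$. It suffices to find a group of automorphisms of $B_0$ that lift to $X$, and a rational polyhedral cone of semiample classes whose translates cover the ample cone of $B_0$. The latter property passes to subgroups of finite index. There are only finitely many minimal models of $X$ over $B_0$ up to isomorphism \cite{Ka,Li}. So it is enough that the automorphisms lift birationally.

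If $\dim B_0=3$, then $B_0=A/G$ by (K2). Its ample cone is the cone of positive symmetric elements in the algebra $\mathrm{End}(A)^G\otimes\R$, for an invariant Rosati involution. By reduction theory, as in \cite{PS}, the units of $\mathrm{End}(A)^G$ act on it with a rational polyhedral fundamental domain. For a suitable origin the translation parts of $G$ are torsion. So a subgroup of finite index commutes with $G$ and acts on $B_0$.

If $\dim B_0=2$, the elliptic surface over a general very ample curve has Euler number zero. So in codimension one all fibers are multiples of smooth elliptic curves, and the $j$-invariant is constant. Let $\Delta=\sum(1-1/m_i)\Delta_i$ record the multiple fibers. Then $(B_0,\Delta)$ is klt and $K_{B_0}+\Delta\equiv0$ \cite{Am}. Totaro \cite{Tot} proved that $\Aut(B_0,\Delta)$ acts on the effective nef cone with a rational polyhedral fundamental domain. Over the complement of a finite set in $(B_0)_{\rm reg}\setminus\Delta$, the polarized family $(X,H)$ is a bundle with finite structure group. It is determined by a homomorphism from a finitely generated fundamental group to that finite group. There are finitely many such homomorphisms. So a subgroup of finite index of $\Aut(B_0,\Delta)$ lifts birationally.
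\end{proof}

\begin{lemma}\label{minimal}
Let $D$ be nef, with $H^2\cdot\gamma^*D\ge H^2\cdot D$ for all $\gamma\in\Aut(X)$. Then $D$ is semiample.
\end{lemma}
\begin{proof}
Take $x_i$ as in the definition of tameness. Pass to a subsequence along which each $\gamma_i^*P_j$ is either constant or has degree tending to infinity, and $b_{ij}\to b_j$. In the second case $b_j=0$. The class $D'=\gamma_1^*\sum b_jP_j$ is semiample, and $D-D'$ is nef. Moreover $\gamma_1^*(\gamma_i^*)^{-1}x_i\to D'$. Since $x_i-D$ is nef, the hypothesis gives $H^2D'\ge H^2D$. Hence $D=D'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Enumerate the classes of semiample divisors, and let $\Sigma_i$ be the cone spanned by the first $i$ of them. We claim that the translates of some $\Sigma_i$ contain all rational ample classes.

If not, choose a rational ample $x_i$ outside all translates of $\Sigma_i$. We may assume that $x_i$ minimizes $H^2\cdot x$ in its orbit, that $H^2x_i=1$, and that $x_i\to D$. By Lemma \ref{minimal}, $D=f^*A$ for a contraction $f:X\to B$ and an ample class $A$. By Lemma \ref{relative},
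$$x_i=\gamma_i^*y_i,\qquad y_i=\sum b_{ij}P_j+f^*A_i,\qquad\gamma_i\in\Aut(X/B).$$
Let $\ell$ be a sum of contracted curves that span $N_1(X/B)$. Then $\gamma_i^*P_j\cdot\ell\ge1$, so $\sum_jb_{ij}\le x_i\cdot\ell\to0$. Both $y_i$ and $x_i-f^*A_i$ are nef. So a subsequence of the $A_i$ converges to a class $A'$ with $D-f^*A'$ nef. By minimality, $H^2f^*A'=\lim H^2y_i\ge1=H^2D$. Hence $A'=A$. For large $i$ the $A_i$ therefore lie in a fixed rational polyhedral cone of ample classes, and the $y_i$ lie in a fixed $\Sigma_n$. This contradiction proves the claim.

By (K1), $\mathrm{Nef}^e(X)$ is the convex hull of the rational nef classes. Looijenga's theorem \cite[4.1 and 4.14]{Lo}, in the form given in \cite[Section 3]{Li}, says that this hull has a rational polyhedral fundamental domain once the translates of one polyhedral subcone contain all rational ample classes. The generators of the domain are semiample by (K1).
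\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}.(ii)]
If $\dim B_0\ge2$, then $X$ is birational to a quotient of one of the two excluded kinds \cite{SBW,OS}. Otherwise Lemma \ref{tame} applies. If $\Aut(X)$ is finite, then $\mathrm{Nef}^e(X)$ is closed by Theorem \ref{main1}. It is then the whole nef cone, and (K1) applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} Ambro, F. \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. {\bf 141} (2005), 385--403.
\bibitem{AI} Ambro, F., Ito, A. \emph{Successive minima of line bundles}, Adv. Math. {\bf 365} (2020), 107045.
\bibitem{Bi} Birkar, C. \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES {\bf 115} (2012), 325--368.
\bibitem{CP} Campana, F., P\u{a}un, M. \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES {\bf 129} (2019), 1--49.
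\bibitem{dFKL} de Fernex, T., K\"uronya, A., Lazarsfeld, R. \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. {\bf 337} (2007), 443--455.
\bibitem{EKL} Ein, L., K\"uchle, O., Lazarsfeld, R. \emph{Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995), 193--219.
\bibitem{Fl} Flenner, H. \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. {\bf 59} (1984), 635--650.
\bibitem{FO} Fu, X., Ouyang, Z. \emph{Rigid and nonrigid isotropic nef classes on K3 surfaces}, preprint, arXiv:2609.33632.
\bibitem{GGK} Greb, D., Guenancia, H., Kebekus, S. \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. {\bf 23} (2019), 2051--2124.
\bibitem{HT} Hein, H.-J., Tosatti, V. \emph{Smooth asymptotics for collapsing Calabi-Yau metrics}, Comm. Pure Appl. Math. {\bf 78} (2025), 382--499.
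\bibitem{HP} H\"oring, A., Peternell, T. \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. {\bf 216} (2019), 395--419.
\bibitem{HK} Hwang, J.-M., Keum, J. \emph{Seshadri-exceptional foliations}, Math. Ann. {\bf 325} (2003), 287--297.
\bibitem{Ka} Kawamata, Y. \emph{On the cone of divisors of Calabi-Yau fiber spaces}, Internat. J. Math. {\bf 8} (1997), 665--687.
\bibitem{KMM} Keel, S., Matsuki, K., McKernan, J. \emph{Log abundance theorem for threefolds}, Duke Math. J. {\bf 75} (1994), 99--119; correction, {\bf 122} (2004), 625--630.
\bibitem{Ko} Koll\'ar, J. \emph{Flops}, Nagoya Math. J. {\bf 113} (1989), 15--36.
\bibitem{La} Lazarsfeld, R. \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{LM} Lazarsfeld, R., Musta\c{t}\u{a}, M. \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.
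\bibitem{LOP} Lazi\'c, V., Oguiso, K., Peternell, T. \emph{The Morrison-Kawamata cone conjecture and abundance on Ricci flat manifolds}, arXiv:1611.00556.
\bibitem{LP} Lazi\'c, V., Peternell, T. \emph{On the cone conjecture for Calabi-Yau manifolds with Picard number two}, Math. Res. Lett. {\bf 20} (2013), 1103--1113.
\bibitem{LTZ} Lee, M.-C., Tosatti, V., Zhang, J. \emph{Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, preprint, arXiv:2602.19913.
\bibitem{Le} Lehmann, B. \emph{Numerical triviality and pullbacks}, J. Pure Appl. Algebra {\bf 219} (2015), 5637--5649.
\bibitem{Li} Li, Z. \emph{On the relative Morrison-Kawamata cone conjecture (II)}, arXiv:2309.04673.
\bibitem{LZ} Li, Z., Zhao, H. \emph{On the relative Morrison-Kawamata cone conjecture}, arXiv:2206.13701.
\bibitem{Lo} Looijenga, E. \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. {\bf 150} (2014), 1939--1962.
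\bibitem{Mo} Morrison, D.R. \emph{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque {\bf 218} (1993), 243--271.
\bibitem{Na} Nakayama, N. \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem{OS} Oguiso, K., Sakurai, J. \emph{Calabi-Yau threefolds of quotient type}, Asian J. Math. {\bf 5} (2001), 43--77.
\bibitem{OAI} OpenAI, \emph{Numerical semiampleness of nef adjoint divisors}, preprint, October 2026, github.com/openai/math.
\bibitem{PS} Prendergast-Smith, A. \emph{The cone conjecture for abelian varieties}, J. Math. Sci. Univ. Tokyo {\bf 19} (2012), 243--261.
\bibitem{SBW} Shepherd-Barron, N.I., Wilson, P.M.H. \emph{Singular threefolds with numerically trivial first and second Chern classes}, J. Algebraic Geom. {\bf 3} (1994), 265--281.
\bibitem{Sh} Shokurov, V.V. \emph{3-fold log models}, J. Math. Sci. {\bf 81} (1996), 2667--2699.
\bibitem{Sz} Sz\'ekelyhidi, G. \emph{Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, preprint, 2025.
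\bibitem{To1} Tosatti, V. \emph{Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. {\bf 11} (2009), 755--776.
\bibitem{To2} Tosatti, V. \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. {\bf 84} (2010), 427--453.
\bibitem{To3} Tosatti, V. \emph{Ricci-flat metrics on Calabi-Yau manifolds}, arXiv:2509.25607.
\bibitem{TWY} Tosatti, V., Weinkove, B., Yang, X. \emph{The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. {\bf 140} (2018), 653--698.
\bibitem{Tot} Totaro, B. \emph{The cone conjecture for Calabi-Yau pairs in dimension 2}, Duke Math. J. {\bf 154} (2010), 241--263.
\bibitem{Wi1} Wilson, P.M.H. \emph{Calabi-Yau manifolds with large Picard number}, Invent. Math. {\bf 98} (1989), 139--155.
\bibitem{Wi2} Wilson, P.M.H. \emph{The existence of elliptic fibre space structures on Calabi-Yau threefolds}, Math. Ann. {\bf 300} (1994), 693--703.
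\end{thebibliography}
\end{document}
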